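\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem*{question*}{Question}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\Ku}{\operatorname{Ku}}
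\newcommand{\Db}{\mathrm{D}^{\mathrm{b}}}
\newcommand{\Exc}{\operatorname{Exc}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\QDM}{\operatorname{QDM}}
\newcommand{\kod}{\operatorname{kod}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\type}{\operatorname{type}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\tors}{\mathrm{tors}}

\numberwithin{equation}{section}

\title[Birational invariance of Kuznetsov components]
{Birational invariance of Kuznetsov components of cubic fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that two birational smooth cubic fourfolds have equivalent
Kuznetsov components, unless both components are derived categories of
K3 surfaces. In every case, the difference between the two components is
given exactly by the K3 surfaces underlying the exceptional divisors of
the birational map and of its inverse. The proof rests on the constancy
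of the eigenspaces of quantum multiplication on $H^{3,1}$. This lets us
follow Iritani's blow-up formula in integral cohomology, where the
derived Torelli theorem of Guo and Zhang applies. As an application, the
K3 surfaces underlying the exceptional divisors of a Cremona
transformation of $\PP^4$ and of its inverse are Fourier--Mukai partners
in pairs.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:introduction}

All varieties are complex, and all functors are exact and $\CC$-linear.

\subsection{Birational invariance}
The intermediate Jacobian of a rationally connected threefold is uniquely
a product of indecomposable principally polarized abelian varieties. A
blow-up adds at most the Jacobian of a curve, so the factors that are not
Jacobians depend only on the birational class. For cubics this gives the
following.

\begin{theorem*}[Clemens--Griffiths \cite{CG72}]
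Birational smooth cubic threefolds have isomorphic principally polarized
intermediate Jacobians.
\end{theorem*}

For a smooth cubic fourfold $X$, Kuznetsov \cite{Kuz10,Kuz16} proposed
that the role of the intermediate Jacobian is played by the K3 category
\[
  \Ku(X):=\langle\cO_X,\cO_X(1),\cO_X(2)\rangle^\perp\subset\Db(X).
\]
Blowing up a fourfold adds derived categories of varieties of dimension
at most two. However, semiorthogonal decompositions do not have the
Jordan--H\"older property, so the argument for threefolds does not carry
over. The basic question of Kuznetsov's program is therefore the
following.

\begin{question*}
Suppose that $\Ku(X)$ is not the derived category of a K3 surface. Is
$\Ku(X)$ determined by the birational class of $X$?
\end{question*}

Katzarkov, Kontsevich, Pantev and Yu \cite{KKPY25} proved that a very
general cubic fourfold is irrational. They used birational invariants,
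called Hodge atoms, built from rational Hodge structures and Iritani's
blow-up formula for quantum cohomology \cite{Iri23}; see
\cite{BMP26,BFGMP26} for other Fano fourfolds. Gu\'er\'e \cite{Gue26}
showed that the rational Hodge structure of a rational cubic fourfold
comes from a K3 surface, and an integral version of this statement is
given by Singh \cite{Sin26}. According to \cite{OAI26}, a cubic fourfold
can be irrational even though $\Ku(X)$ is the derived category of a K3
surface. On the categorical side, Guo and Zhang \cite{GZ26} proved that
$\Ku(X)$ is determined by its integral Mukai lattice. The rational Hodge
structure is not enough for this.

We answer the question affirmatively for every smooth cubic fourfold, and
we describe what happens when its hypothesis fails. For a birational map
$f\colon W\dashrightarrow W'$ of smooth projective fourfolds, let
$\Exc(f)$ be the finite set of prime divisors of $W$ contracted by $f$.
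Let $\cK(f)$ be the multiset with one entry $\Db(S)$ for each
$E\in\Exc(f)$ that is birational to $S\times\PP^1$ with $S$ a K3 surface.
Write $T(X)\subset H^4(X,\ZZ)$ for the transcendental lattice.

\begin{theorem}\label{thm:main}
Let $f\colon X\dashrightarrow Y$ be a birational map between smooth cubic
fourfolds.
\begin{enumerate}
\item[(a)] Up to equivalence of their entries, there is an equality of
multisets
\[
  \{\Ku(X)\}\sqcup\cK(f^{-1})=\{\Ku(Y)\}\sqcup\cK(f).
\]
\item[(b)] Suppose that $\Ku(X)$ is not equivalent to the derived
category of a K3 surface. Then the closure of the graph of $f$ induces a
Hodge isometry $f_*\colon T(X)\to T(Y)$, and there is an equivalence
$\Psi\colon\Ku(X)\to\Ku(Y)$ with $\Psi_*=f_*$ on $T(X)$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:main}
If $X$ and $Y$ are birational smooth cubic fourfolds, then either
$\Ku(X)\simeq\Ku(Y)$, or both categories are derived categories of K3
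surfaces. If $\Ku(X)$ is not the derived category of a K3 surface, then
only finitely many smooth cubic fourfolds, up to isomorphism, are
birational to $X$, and their Fano varieties of lines are all derived
equivalent.
\end{corollary}

The second alternative cannot be dropped: Pfaffian cubics are rational,
and their K3 surfaces vary in moduli. K3 surfaces are always untwisted
here, so Theorem~\ref{thm:main}(b) covers, for example, a very general
cubic containing a plane. Our results concern birational maps only. We do
not prove that $\Ku(X)$ is a stable birational invariant, nor that it
embeds in the derived category of every birational model of $X$.

\subsection{Cremona transformations}
Hassett and Lai \cite{HL18} constructed a Cremona transformation of
$\PP^4$ such that the base loci of the map and of its inverse are
birational to nonisomorphic K3 surfaces. These surfaces are
Fourier--Mukai partners. Lin and Shinder \cite{LS24} studied the
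exceptional divisors of birational maps systematically, and used this
example to show that their motivic invariant is nonzero on the Cremona
group. Our method shows that the derived equivalence in the example is
forced.

\begin{theorem}\label{thm:cremona}
Let $W$ be a smooth projective fourfold with $h^{2,0}(W)=0$, and let $f$
be a birational self-map of $W$. List the divisors in $\Exc(f)$ that are
birational to $Z\times\PP^1$ for a minimal surface $Z$ with $p_g(Z)>0$,
and let $Z_1,\dots,Z_a$ be the resulting surfaces. Define
$Z'_1,\dots,Z'_b$ in the same way for $f^{-1}$.

Then $a=b$. After reordering, $Z_i$ and $Z'_i$ have the same Kodaira
dimension, the same Hodge numbers, and Hodge isometric integral
transcendental lattices. If $Z_i$ is a K3 or abelian surface, then
$\Db(Z_i)\simeq\Db(Z'_i)$.
\end{theorem}

\subsection{Strategy of the proof}
Section~\ref{sec:lattices} reduces the comparison of categories to that
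of transcendental lattices, by means of \cite{GZ26}. In
Section~\ref{sec:blocks} we decompose cohomology into eigenspaces of
quantum multiplication by the Euler field, as in \cite{KKPY25}. The
numerical invariants that distinguish K3 surfaces from other surfaces are
essentially those of \cite{Gue26}. The main observation is that, for a
fourfold with $h^{2,0}=0$, the eigenspaces in $H^{3,1}$ do not depend on
the quantum parameters. Each of them therefore determines a sublattice of
integral cohomology.

In Section~\ref{sec:blowups} we show that these sublattices are preserved
by pull-back under a blow-up. We then determine the invariants of all
cubic fourfolds from a single rational example, without computing any of
their Gromov--Witten invariants. Weak factorization gives
Theorem~\ref{thm:main} in Section~\ref{sec:proof} and
Theorem~\ref{thm:cremona} in Section~\ref{sec:cremona}.

\section{Transcendental lattices}\label{sec:lattices}

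This section records the form of the derived Torelli theorem that we
need.

\subsection{Conventions}
For a smooth projective fourfold $W$, we give $H^4(W,\ZZ)/\tors$ the
\emph{negative} of the intersection form, and we suppress the Tate twist
that puts it in weight two. For a smooth projective surface $Z$, the
transcendental lattice $T(Z)$ is the smallest primitive sub-Hodge
structure of $H^2(Z,\ZZ)/\tors$ whose complexification contains
$H^{2,0}(Z)$. With the intersection form, it is a birational invariant of
$Z$.

Let $\cA$ be either $\Ku(X)$ for a smooth cubic fourfold $X$, or $\Db(S)$
for a projective K3 surface $S$. Its Mukai lattice $\widetilde H(\cA,\ZZ)$
is even and unimodular of signature $(4,20)$. Let $N(\cA)$ be its
algebraic part and let $T(\cA):=N(\cA)^\perp$. Then $T(\Db(S))=T(S)$. By
\cite[\S2]{AT14}, we have $T(\Ku(X))=T(X)$, and $N(\Ku(X))$ contains a
primitive copy of the root lattice $A_2$.

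\subsection{From lattices to categories}

\begin{theorem}[{Guo--Zhang \cite[Theorem~1.1]{GZ26}}]\label{thm:gz}
For smooth cubic fourfolds $X$ and $Y$, each orientation-preserving Hodge
isometry $\widetilde H(\Ku(X),\ZZ)\to\widetilde H(\Ku(Y),\ZZ)$ is the
action of some equivalence $\Ku(X)\to\Ku(Y)$.
\end{theorem}

\begin{lemma}\label{lem:torelli}
Let each of $\cA$ and $\cA'$ be the Kuznetsov component of a smooth cubic
fourfold or the derived category of a projective K3 surface. If there is
a Hodge isometry $g\colon T(\cA)\to T(\cA')$, then $\cA\simeq\cA'$. If
both are Kuznetsov components, the equivalence can be chosen to induce
$g$.
\end{lemma}

\begin{proof}
For two K3 surfaces this is Orlov's theorem \cite{Orl97}.

Suppose that both categories are Kuznetsov components. The lattices
$N(\cA)$ and $N(\cA')$ have the same signature, and $g$ induces an
isomorphism of their discriminant forms. Since both contain $A_2$
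primitively, every such isomorphism lifts to an isometry. This is clear
in rank two. In higher rank it is shown in
\cite[proof of Proposition~6.1]{GZ26}, using
\cite[Chapter~VIII]{MM09}. Hence $g$ extends to a Hodge isometry of Mukai
lattices. The reflection in a vector of square $2$ in $A_2$ reverses the
orientation and is the identity on the transcendental lattice. So we may
take the extension to preserve orientations, and Theorem~\ref{thm:gz}
applies.

Finally, let $\cA=\Ku(X)$ and $\cA'=\Db(S)$. The lattice $N(\cA')$
contains a hyperbolic plane, so the primitive embedding of $T(S)$ in the
Mukai lattice is unique up to isometry \cite[Theorem~1.14.4]{Nik80}.
Thus $N(\cA)$ contains a hyperbolic plane as well. By
\cite[Corollary~29.7]{BLMNPS21}, we have $\Ku(X)\simeq\Db(S')$ for a
projective K3 surface $S'$. Then $T(S')\cong T(X)\cong T(S)$, and the
first case gives $\Db(S')\simeq\Db(S)$.
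\end{proof}

\section{Blocks}\label{sec:blocks}

Here we construct a canonical decomposition of $H^{3,1}$ for fourfolds
without holomorphic two-forms, and we make the corresponding calculation
for surfaces.

\subsection{Quantum multiplication}\label{sec:quantum}
For a smooth projective variety $V$, set
\[
  H^*(V):=H^*(V,\CC),\qquad
  H^{(k)}(V):=\bigoplus_{p-q=k}H^{p,q}(V).
\]
Choose a homogeneous basis $\{\phi_a\}$ of $H^{(0)}(V)$ with $\phi_0=1$,
and write $t=\sum t^a\phi_a$. Let $Q^d$ be the Novikov monomial of an
effective curve class $d$; curve classes are taken modulo torsion. Put
\[
  \deg Q^d=2c_1(V)\cdot d,\qquad \deg t^a=2-\deg\phi_a.
\]
Let $R_V\subset\CC[[Q,t]]$ be the ring of finite sums of homogeneous
series.

Order the monomials $Q^dt^m$ first by $h\cdot d+|m|$, for an ample class
$h$, and then lexicographically. Every nonzero series has a smallest
monomial, and this assignment is multiplicative. In particular, $R_V$ is
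a domain. Let $\Omega_V$ be an algebraic closure of $\Frac R_V$.

The big quantum product at $t$ is the product on $H^*(V)\otimes R_V$
defined by
\[
  \int_V(x\star y)\cup w
  =\sum_{d,n}\frac{Q^d}{n!}\langle x,y,w,t,\dots,t\rangle_{0,n+3,d}.
\]
Define the Euler field, its multiplication operator and the grading
operator by
\[
  \cE:=c_1(V)+\sum_a\Bigl(1-\frac{\deg\phi_a}{2}\Bigr)t^a\phi_a,\qquad
  \kappa_V:=\cE\star,\qquad
  \mu|_{H^i(V)}:=\frac{i-\dim V}{2}.
\]
Gromov--Witten classes are algebraic. Hence the commuting operators
$\phi_a\star$ and $\kappa_V$ preserve each $H^{(k)}(V)\otimes R_V$.

We use the derivations $\partial=\partial/\partial t^a$, and the
derivations $\partial=\partial_\xi$ for $\xi\in H^{1,1}(V)$, where
$\partial_\xi Q^d=(\xi\cdot d)Q^d$ and $\partial_\xi t^a=0$. Set
$C_\partial:=\phi_a\star$ in the first case and $C_\partial:=\xi\star$ in
the second. The quantum connection
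\[
  \nabla_\partial=\partial+z^{-1}C_\partial,\qquad
  \nabla_{z\partial_z}=z\partial_z-z^{-1}\kappa_V+\mu
\]
is flat; see \cite[\S2]{Iri23}. The coefficient of $z^{-1}$ in
$[\nabla_{z\partial_z},\nabla_\partial]=0$ gives
\begin{equation}\label{eq:flatness}
  \partial\kappa_V=C_\partial+[C_\partial,\mu].
\end{equation}

\begin{lemma}\label{lem:constants}
These derivations extend uniquely to $\Omega_V$, and their common kernel
there is $\CC$.
\end{lemma}

\begin{proof}
Derivations extend uniquely along algebraic extensions in characteristic
zero. Suppose that $u/v$ is killed by all of them, where $u,v\in R_V$ are
nonzero. The derivations $t^a\partial/\partial t^a$ and $\partial_\xi$
act diagonally on monomials, and their weights separate monomials.
Comparing smallest terms in $v\,\partial u=u\,\partial v$, we see that
$u$ and $v$ have the same smallest monomial. Choose $c\in\CC$ so that
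this monomial cancels in $u-cv$. The same argument applied to $(u-cv)/v$
forces $u=cv$.

Now suppose that $x\in\Omega_V$ is killed by all the derivations.
Differentiating its monic minimal polynomial over $\Frac R_V$ shows that
the coefficients are killed too. Thus $x$ is algebraic over $\CC$.
\end{proof}

\begin{definition}\label{def:type}
Let $\lambda$ be an eigenvalue of $\kappa_V$ over $\Omega_V$, or over a
field to which the parameters have been specialized. Let
$H_\lambda=\bigoplus_kH^{(k)}_\lambda$ be its generalized eigenspace, and
let $N_\lambda$ be the restriction of $\kappa_V-\lambda$ to
$H^{(0)}_\lambda$. Put
\[
  \nu(\lambda):=
  \begin{cases}
    0&\text{if }\rk N_\lambda\le1,\\
    1&\text{if }\rk N_\lambda\ge2\text{ and }N_\lambda^2=0,\\
    2&\text{otherwise.}
  \end{cases}
\]
The \emph{type} of $\lambda$ is
$\bigl(\dim H^{(0)}_\lambda,\dim H^{(1)}_\lambda,
\dim H^{(2)}_\lambda,\nu(\lambda)\bigr)$.
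\end{definition}

The type is unchanged by field extensions.

\subsection{Constancy of the eigenspaces}
Let $W$ be a smooth projective fourfold with $h^{2,0}(W)=0$. By duality
$h^{4,2}(W)=0$, so $H^{(2)}(W)=H^{3,1}(W)$.

\begin{proposition}\label{prop:constant}
Every generalized eigenspace of $\kappa_W$ on
$H^{3,1}(W)\otimes\Omega_W$ has the form $B\otimes\Omega_W$ for a complex
subspace $B\subset H^{3,1}(W)$.
\end{proposition}

\begin{proof}
Let $k$ be the restriction of $\kappa_W$ to
$H^{3,1}(W)\otimes\Omega_W$. Let $P$ be the spectral projector onto a
generalized eigenspace; it is a polynomial in $k$. The operator $\mu$
vanishes on $H^{3,1}(W)$, and $C_\partial$ preserves this space.
Therefore \eqref{eq:flatness} restricts to $\partial k=C_\partial$. In
particular, $\partial k$ commutes with $k$, and hence with $P$.

Differentiating $[k,P]=0$ now gives $[k,\partial P]=0$, so $\partial P$
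commutes with $P$. Differentiating $P^2=P$ then gives
$(1-2P)\,\partial P=0$. Since $1-2P$ is invertible, $\partial P=0$. By
Lemma~\ref{lem:constants}, the entries of $P$ lie in $\CC$.
\end{proof}

\begin{definition}
The nonzero subspaces $B$ in Proposition~\ref{prop:constant} are the
\emph{blocks} of $W$. The \emph{type} of a block is the type of its
eigenvalue, computed on all of $H^*(W)\otimes\Omega_W$. The
\emph{lattice} of a block is the smallest primitive sub-Hodge structure
$T_B\subset H^4(W,\ZZ)/\tors$ with $B\subset T_B\otimes\CC$.
\end{definition}

Thus $H^{3,1}(W)$ is the direct sum of the blocks of $W$.

\subsection{Surfaces}
Let $Z$ be a smooth projective surface with $p_g(Z)>0$, and let $Z_0$ be
its minimal model. Write
\[
  H^*(Z)=H^*(Z_0)\oplus\CC e_1\oplus\dots\oplus\CC e_l,
\]
where the $e_i$ are the total transforms of the exceptional curves of a
sequence of point blow-ups $Z\to Z_0$. Let $t^{\pt}$ be the coordinate of
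the point class, and put $y_i:=Q^{e_i}\exp(t\cdot e_i)$. Define
\[
  \type(Z):=\bigl(h^{1,1}(Z_0)+2,\ 2h^{1,0}(Z_0),\ p_g(Z_0),\
  \kod(Z_0)\bigr),
\]
where $\kod$ is the Kodaira dimension. By the classification of surfaces,
$Z_0$ is a K3 surface if and only if $\type(Z)=(22,0,1,0)$. We call this
the \emph{K3 type}.

\begin{lemma}\label{lem:surface}
The entries of $\kappa_Z$ are polynomials in $t^0$, $t^{\pt}$ and the
$y_i$. Give these arbitrary values in a field containing $\CC$, with all
$y_i\ne0$. Then $H^{2,0}(Z)$ lies in the generalized eigenspace of the
eigenvalue $t^0$, and this eigenvalue has type $\type(Z)$.
\end{lemma}

\begin{proof}
We first compute the genus-zero invariants in nonzero curve classes. The
surface $Z_0$ is not uniruled, so it contains at most countably many
rational curves. By deformation invariance, we may assume that $Z$ is the
blow-up of $l$ distinct points lying on none of them. A nonconstant
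stable map of genus zero then either avoids all the exceptional curves or
has image equal to one of them.

In the first case, its class $d$ satisfies $c_1(Z)\cdot d\le0$, since
$K_{Z_0}$ is nef. The unpointed moduli space has virtual dimension
$c_1(Z)\cdot d-1<0$, so all invariants in class $d$ vanish.

In the second case, $d=me_i$. Insertions of $1$ give zero. So do
insertions from $H^{>0}(Z_0)$, because they restrict to zero on the
exceptional curve. Only divisor insertions remain, and the virtual
dimension forces $m=1$. The unpointed moduli space is then a reduced
point.

It follows that $\star$ is the cup product on $H^*(Z_0)$, and that
\[
  e_i\star H^{>0}(Z_0)=0,\qquad
  e_i\star e_j=\delta_{ij}(y_ie_i-\pt).
\]
Together with
\[
  \cE=t^0+c_1(Z_0)-\sum_ie_i-t^{\pt}\,\pt,
\]
this proves the first assertion.

The elements $\varepsilon_i:=y_i^{-1}e_i-y_i^{-2}\pt$ are orthogonal
idempotents, each spanning a one-dimensional factor of the quantum
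algebra. The remaining factor $A$ is spanned by $1-\sum\varepsilon_i$ and
$H^{>0}(Z_0)$, and is isomorphic to the ordinary cohomology ring of
$Z_0$. Since $e_i=y_i\varepsilon_i+y_i^{-1}\pt$, the operator $\kappa_Z$
acts on $\varepsilon_i$ by $t^0-y_i\ne t^0$. On $A$ it acts as cup
product with
\[
  t^0+c_1(Z_0)-\Bigl(t^{\pt}+\sum_iy_i^{-1}\Bigr)\pt.
\]
Hence $A$ is the generalized eigenspace of $t^0$. This gives the first
three entries of the type.

If $c_1(Z_0)=0$ in $H^2(Z_0,\CC)$, then $N_{t^0}$ has rank at most one.
Otherwise it has rank two, and its square is cup product with
$c_1(Z_0)^2$. So $\nu(t^0)$ is the numerical dimension of $K_{Z_0}$,
which equals $\kod(Z_0)$.
\end{proof}

\section{Comparison under blow-ups}\label{sec:blowups}

We now determine the blocks of a blow-up, and deduce the type of the
block of a cubic fourfold.

\subsection{Iritani's decomposition}
Let $W$ be a smooth projective variety, and let $i\colon Z\to W$ be the
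inclusion of a smooth connected subvariety of codimension $r\ge2$. Let
$\beta\colon\widetilde W\to W$ be the blow-up, with exceptional divisor
$j\colon D\to\widetilde W$ and projection $\pi\colon D\to Z$.

Introduce a variable $q$ of degree $2(r-1)$, and put
$\KK:=\CC((q^{-1/(2r-2)}))$. From now on, $Q$ denotes the Novikov
variable of $W$. The Novikov monomials of $\widetilde W$ and $Z$ are sent
to $\KK[[Q]]$ by
\[
  Q_{\widetilde W}^{\,d}\longmapsto Q^{\beta_*d}q^{-D\cdot d},\qquad
  Q_Z^{\,d}\longmapsto Q^{i_*d}q^{-c_1(N_{Z/W})\cdot d/(r-1)}.
\]
Write $\QDM(V)$ for the quantum $D$-module of $V$ with these
coefficients. It is the free module on $H^*(V)$, with its quantum
connection and Poincar\'e pairing. Its parameter ranges over all of
$H^*(V)$, and $z$ has degree two and is not inverted.

\begin{theorem}[Iritani]\label{thm:iritani}
Let $\tilde\tau$ be the parameter on $H^*(\widetilde W)$. There are
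series
\[
  \tau\in H^*(W)\otimes\KK[[Q,\tilde\tau]],\qquad
  \varsigma_1,\dots,\varsigma_{r-1}\in H^*(Z)\otimes\KK[[Q,\tilde\tau]],
\]
homogeneous of degree two, and an isomorphism
\[
  \Theta\colon\QDM(\widetilde W)\longrightarrow
  \tau^*\QDM(W)\oplus\bigoplus_{m=1}^{r-1}\varsigma_m^*\QDM(Z)
\]
with the following properties.
\begin{enumerate}
\item[(a)] The map $\Theta$ respects the connections and the pairings.
\item[(b)] At $Q=\tilde\tau=0$, the Jacobian of
$(\tau,\varsigma_1,\dots,\varsigma_{r-1})$ is invertible, and $\tau$
involves only negative powers of $q$.
\item[(c)] The $W$-component of $\Theta$ is homogeneous of degree $0$,
and its $Z$-components are homogeneous of degree $-r$.
\item[(d)] For $\alpha\in H^*(W)$, the difference
$\Theta(\beta^*\alpha)-(\alpha,0,\dots,0)$ involves only negative powers
of $q$ at $Q=\tilde\tau=0$.
\item[(e)] The maps $\tau$, $\varsigma_m$ and $\Theta$ are equivariant
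for the action of $\CC^\times$ that has weight $k$ on $H^{(k)}$ and fixes
$Q$, $q$ and $z$.
\end{enumerate}
\end{theorem}

Parts (a)--(d) are contained in \cite[Theorem~5.18]{Iri23}, where the
pull-backs by $\varsigma_m$ are defined using the string and divisor
equations. Part (e) is a special case of the equivariance under the
universal Hodge group on which \cite{KKPY25} is based; see \cite{Iri26}
and also \cite[\S2.4]{Gue26}.

\subsection{The blocks of a blow-up}

\begin{proposition}\label{prop:blowup}
Assume that $W$ is a fourfold with $h^{2,0}(W)=0$. The blocks of
$\widetilde W$ are the following.
\begin{enumerate}
\item[(a)] For each block $B$ of $W$, the subspace $\beta^*B$. It has the
same type as $B$, and its lattice is $\beta^*T_B\cong T_B$.
\item[(b)] If $Z$ is a surface with $p_g(Z)>0$, the subspace
$j_*\pi^*H^{2,0}(Z)$. It has type $\type(Z)$, and its lattice is
$j_*\pi^*T(Z)\cong T(Z)$.
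\end{enumerate}
\end{proposition}

\begin{proof}
Restrict $\tilde\tau$ to $t\in H^{(0)}(\widetilde W)$. The ring
$R:=\KK[[Q,t]]$ is a local domain; let $\Omega$ be an algebraic closure
of its fraction field. By Theorem~\ref{thm:iritani}(e), the series $\tau$
and $\varsigma_m$ now take values in $H^{(0)}$, their Jacobian on
$H^{(0)}$ is still invertible, and $\Theta$ preserves each $H^{(k)}$.
The operator $z\nabla_{z\partial_z}$ reduces to $-\kappa$ at $z=0$. Hence
$\theta:=\Theta|_{z=0}$ is an isometry of $R$-modules satisfying
\begin{equation}\label{eq:intertwine}
  \theta\circ\kappa_{\widetilde W}
  =\Bigl(\kappa_W(\tau)\oplus\bigoplus_m\kappa_Z(\varsigma_m)\Bigr)
  \circ\theta.
\end{equation}

\medskip
\noindent\emph{Step 1: the maps $R_{\widetilde W}\to R$ and $R_W\to R$
are injective.}
The first map is injective because a curve class $d$ on $\widetilde W$ is
determined by $\beta_*d$ and $D\cdot d$.

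The second map is substitution of $\tau$. Let $u=\sum Q^du_d$ be nonzero,
and choose $d$ of minimal degree against an ample class with $u_d\ne0$.
The coefficient of $Q^d$ in the image of $u$ is $u_d(\tau^\circ+x)$,
where
\[
  \tau^\circ:=\tau|_{Q=t=0},\qquad x:=\tau|_{Q=0}-\tau^\circ.
\]
By Theorem~\ref{thm:iritani}(b), the components of $x$ are part of a
coordinate system of $\KK[[t]]$, and $\tau^\circ$ involves only negative
powers of $q$. In these coordinates, the coefficient of $q^0$ in
$u_d(\tau^\circ+x)$ is $u_d(x)\ne0$.

The blocks of $W$ and $\widetilde W$, and their types, can therefore be
computed over $\Omega$.

\medskip
\noindent\emph{Step 2: the operator $\kappa_W(\tau)$ has no eigenvalue in
common with any $\kappa_Z(\varsigma_m)$.}
Since the Jacobian is invertible over $R$, some $R$-linear combination
$\delta$ of the $\partial/\partial t^a$ satisfies $\delta\tau=0$ and
$\delta\varsigma_m=1\in H^0(Z)$ for all $m$. Extend $\delta$ to $\Omega$.
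It kills the entries of $\kappa_W(\tau)$, so it kills the eigenvalues of
that operator.

Let $\varsigma_m^0$ be the $H^0$-component of $\varsigma_m$. The quantum
product does not depend on this component, so $\delta$ kills the entries
of $\kappa_Z(\varsigma_m)-\varsigma_m^0$. Every eigenvalue $\lambda$ of
$\kappa_Z(\varsigma_m)$ thus satisfies $\delta\lambda=1$. This proves the
claim.

\medskip
\noindent\emph{Step 3: matching the blocks over $\Omega$.}
We have $H^{(2)}(Z)=0$ unless $Z$ is a surface with $p_g(Z)>0$. In that
case $r=2$, so there is one copy of $Z$ in \eqref{eq:intertwine}. Each
$y_i$ is sent to a monomial in $Q$ and $q$ times an exponential, which is
nonzero. Hence Lemma~\ref{lem:surface} applies to
$\kappa_Z(\varsigma_1)$.

Consider the list formed by the blocks of $W$ and, if it is nonzero, by
$H^{2,0}(Z)$ with type $\type(Z)$. By \eqref{eq:intertwine} and
Steps~1 and~2, there is a type-preserving bijection
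$\widetilde B\mapsto B$ from the blocks of $\widetilde W$ to this list,
such that
\[
  \theta(\widetilde B\otimes\Omega)=B\otimes\Omega.
\]
Both $\widetilde B$ and $B$ are defined over $\CC$, and $\theta$ is
defined over $R$. It follows that
\begin{equation}\label{eq:containment}
  \theta(\widetilde B)\subset B\otimes R.
\end{equation}

\medskip
\noindent\emph{Step 4: identifying the subspaces.}
Let $\theta_0$ be the restriction of $\theta|_{Q=t=0}$ to
$H^{(2)}\oplus H^{(-2)}$. For $\widetilde W$ and $W$ these spaces lie in
degree four. For $Z$ they lie in degree two, and they vanish unless
$r=2$. By Theorem~\ref{thm:iritani}(c), the entries of $\theta_0$ are
elements of $\KK$ of degree zero, that is, complex numbers. By
Theorem~\ref{thm:iritani}(d), we conclude that
\[
  \theta_0(\beta^*\alpha)=(\alpha,0)
  \qquad\text{for }\alpha\in H^{(\pm2)}(W).
\]
Since $\theta_0$ is an isometry, taking orthogonal complements gives
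\[
  \theta_0\bigl(j_*\pi^*H^{2,0}(Z)\bigr)=H^{2,0}(Z).
\]
Setting $Q=t=0$ in \eqref{eq:containment} gives
$\theta_0(\widetilde B)\subset B$. This is an equality, since the
dimensions agree and $\theta_0$ is injective. Hence the blocks
$\widetilde B=\theta_0^{-1}(B)$ are the subspaces in the statement.

Finally, $\beta^*$ is an isometry onto a direct summand of the integral
Hodge structure $H^4(\widetilde W,\ZZ)/\tors$. If $Z$ is a surface, then
$j_*\pi^*$ identifies $H^2(Z,\ZZ)/\tors$ with the complementary summand,
and it reverses the sign of the intersection form. With our sign
convention, the assertions about lattices follow.
\end{proof}

\subsection{The block of a cubic fourfold}
A smooth cubic fourfold $X$ has $h^{2,0}=0$ and $h^{3,1}=1$. It therefore
has a single block, whose lattice is $T(X)$.

\begin{proposition}\label{prop:cubic}
The block of every smooth cubic fourfold has K3 type.
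\end{proposition}

\begin{proof}
We first show that the type is the same for any two smooth cubics $X$ and
$X'$. Parallel transport gives an isomorphism $H^*(X)\to H^*(X')$ that
preserves the degrees, the pairing, the hyperplane class and the
Gromov--Witten invariants.

The Zariski closure of the monodromy group of $X'$ contains
$\mathrm{SO}(H^4_{\mathrm{prim}}(X',\CC))$ by \cite{Bea86}. This group
therefore preserves the same data. By Witt's theorem, one of its elements
carries the transported lines $H^{3,1}(X)$ and $H^{1,3}(X)$ to
$H^{3,1}(X')$ and $H^{1,3}(X')$. The composite isomorphism preserves each
$H^{(k)}$ and identifies $\kappa_X$ with $\kappa_{X'}$. So the two types
agree.

It remains to treat one cubic. Let $x=(x_0,x_1,x_2)$ and
$y=(y_0,y_1,y_2)$, and let $a(x,y)$ and $b(x,y)$ be general forms of
bidegrees $(2,1)$ and $(1,2)$. Then $X=\{a+b=0\}$ is a general cubic
containing the disjoint planes $\{x=0\}$ and $\{y=0\}$. It is smooth,
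because the Fermat cubic contains two disjoint planes.

The blow-up of $\PP^5$ along the two planes is a $\PP^1$-bundle over
$\PP^2\times\PP^2$, whose point $([x],[y],[s:u])$ maps to $[sx:uy]$. The
strict transform of $X$ has equation $sa+ub=0$. Thus the blow-up
$\widetilde X$ of $X$ along the two planes is also the blow-up of
$\PP^2\times\PP^2$ along
\[
  S:=\{a=b=0\},
\]
which is a smooth K3 surface. Applying Proposition~\ref{prop:blowup} to
$\widetilde X\to\PP^2\times\PP^2$ shows that $\widetilde X$ has exactly
one block, of K3 type. Applying it to the two blow-ups that make up
$\widetilde X\to X$ shows that this block has the same type as the block
of $X$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We use weak factorization \cite[Theorem~0.1.1]{AKMW02}. A birational map
$f\colon W\dashrightarrow W'$ of smooth projective varieties is a
composite
\begin{equation}\label{eq:factorization}
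  W=W_0\dashrightarrow W_1\dashrightarrow\cdots\dashrightarrow W_n=W',
\end{equation}
where the $W_i$ are smooth and projective, and each step or its inverse
is the blow-up of a smooth connected center. The number $h^{2,0}$ is the
same for all the $W_i$.

\subsection{Counting exceptional divisors}
Let $\cG$ be the free abelian group on pairs consisting of a Hodge
isometry class of lattices and a type. For a smooth projective fourfold
$W$ with $h^{2,0}(W)=0$, set
\[
  \langle W\rangle:=\sum_{B}\bigl(T_B,\type(B)\bigr)\in\cG,
\]
where $B$ runs over the blocks of $W$.

If an irreducible threefold $E$ is birational to $Z\times\PP^1$ for a
surface $Z$ with $p_g(Z)>0$, set $[E]:=(T(Z),\type(Z))$. Otherwise set
$[E]:=0$. This is well defined, because such a surface $Z$ is birational
to the base of the maximal rationally connected fibration of $E$. The
telescoping argument in the next proof is that of Lin and Shinder
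\cite{LS24}.

\begin{proposition}\label{prop:formula}
Let $f\colon W\dashrightarrow W'$ be a birational map of smooth
projective fourfolds with $h^{2,0}=0$. Then
\begin{equation}\label{eq:formula}
  \langle W\rangle+\sum_{E\in\Exc(f^{-1})}[E]
  =\langle W'\rangle+\sum_{E\in\Exc(f)}[E]
  \qquad\text{in }\cG.
\end{equation}
\end{proposition}

\begin{proof}
Identify the function fields of the varieties in
\eqref{eq:factorization}, and regard prime divisors as valuations. Let
$\chi_i$ be the characteristic function of the set of prime divisors of
$W_i$. Each difference $\chi_i-\chi_{i+1}$ has finite support, and
\begin{align*}
  \sum_{E\in\Exc(f)}[E]-\sum_{E\in\Exc(f^{-1})}[E]
  &=\sum_E(\chi_0-\chi_n)(E)\,[E]\\
  &=\sum_{i=0}^{n-1}\sum_E(\chi_i-\chi_{i+1})(E)\,[E].
\end{align*}
It is therefore enough to treat the blow-up $\widetilde W\to W$ of a
center $Z$ of codimension $r$. Its exceptional divisor $D$ is birational
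to $Z\times\PP^{r-1}$. Thus $[D]=(T(Z),\type(Z))$ if $Z$ is a surface
with $p_g(Z)>0$, and $[D]=0$ otherwise. In both cases,
Proposition~\ref{prop:blowup} gives
$\langle\widetilde W\rangle=\langle W\rangle+[D]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Apply \eqref{eq:formula} to $f\colon X\dashrightarrow Y$, and keep only
the terms of K3 type. By Proposition~\ref{prop:cubic}, the lattices on
the left are $T(X)$ and the $T(S)$ with $\Db(S)$ in $\cK(f^{-1})$. Those
on the right are $T(Y)$ and the $T(S)$ with $\Db(S)$ in $\cK(f)$. Since
$\cG$ is free, the two lists agree up to order and Hodge isometry. By
Lemma~\ref{lem:torelli}, corresponding categories are equivalent.
\end{proof}

\subsection{The induced equivalence}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Choose a factorization \eqref{eq:factorization} with $W_0=X$ and
$W_n=Y$. We construct blocks $B_i$ of $W_i$, all of K3 type, together
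with Hodge isometries $g_i\colon T(X)\to T_{B_i}$. Start with
$B_0:=H^{3,1}(X)$ and the identity map.

If the next step is a blow-up $\beta\colon W_{i+1}\to W_i$, put
$B_{i+1}:=\beta^*B_i$ and $g_{i+1}:=\beta^*g_i$.

Suppose instead that it is a blow-up $\beta\colon W_i\to W_{i+1}$ with
center $Z$. If $B_i$ were the block in Proposition~\ref{prop:blowup}(b),
then $Z$ would have K3 type. Its minimal model would be a K3 surface $S$
with $T(S)\cong T(X)$. Lemma~\ref{lem:torelli} would then give
$\Ku(X)\simeq\Db(S)$, contrary to the hypothesis. Hence
$B_i=\beta^*B_{i+1}$ for a block $B_{i+1}$ of K3 type, and we define
$g_{i+1}$ by $\beta^*g_{i+1}=g_i$.

The only block of $Y$ is $H^{3,1}(Y)$, so $g_n$ is a Hodge isometry
$T(X)\to T(Y)$. Choose a smooth projective fourfold $V$ with compatible
birational morphisms $p_i\colon V\to W_i$. By construction, $p_i^*g_i$ is
independent of $i$. Therefore
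\[
  g_n=p_{n*}p_n^*g_n=p_{n*}p_0^*|_{T(X)}.
\]
The right-hand side is the action of the closure of the graph of $f$.
Lemma~\ref{lem:torelli} provides an equivalence inducing it.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
If $\Ku(X)\not\simeq\Ku(Y)$, then Theorem~\ref{thm:main}(a) shows that
$\Ku(X)$ occurs in $\cK(f)$ and that $\Ku(Y)$ occurs in $\cK(f^{-1})$.
This proves the first assertion.

Suppose that $\Ku(X)$ is not the derived category of a K3 surface. Every
smooth cubic $Y$ birational to $X$ then satisfies $\Ku(Y)\simeq\Ku(X)$,
and the equivalences constructed in \cite{GZ26} are of Fourier--Mukai
type. There are only finitely many such $Y$ by
\cite[Theorem~1.1]{Huy17}. By \cite[Theorem~A]{KS25}, the derived
category of the Fano variety of lines is the symmetric square of the
Kuznetsov component, which gives the last assertion.
\end{proof}

\begin{remark}
For a birational map $f\colon X\dashrightarrow\PP^4$, formula
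\eqref{eq:formula} gives
\[
  \{\Ku(X)\}\sqcup\cK(f^{-1})=\cK(f).
\]
Thus $f$ contracts a divisor birational to $S\times\PP^1$, where $S$ is a
K3 surface with $\Db(S)\simeq\Ku(X)$. In particular, we recover the
necessary conditions for rationality in \cite{KKPY25,Gue26,Sin26}.
\end{remark}

\section{Birational self-maps of fourfolds}\label{sec:cremona}

For a self-map, the blocks of the fourfold cancel from
\eqref{eq:formula}, so we need no information about them.

\begin{proof}[Proof of Theorem~\ref{thm:cremona}]
Taking $W'=W$ in Proposition~\ref{prop:formula}, we obtain
\[
  \sum_{i=1}^a\bigl(T(Z_i),\type(Z_i)\bigr)
  =\sum_{i=1}^b\bigl(T(Z'_i),\type(Z'_i)\bigr)
  \qquad\text{in }\cG.
\]
Hence $a=b$, and the terms agree after reordering. The type of a minimal
surface determines its Hodge numbers and its Kodaira dimension. In
particular, $Z_i$ is a K3 surface, or an abelian surface, exactly when
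$Z'_i$ is. Two K3 surfaces, or two abelian surfaces, with Hodge isometric
transcendental lattices are derived equivalent
\cite[Theorem~5.1]{BM01}.
\end{proof}

\begin{remark}
By the example of \cite{HL18}, derived equivalence cannot be replaced by
isomorphism in Theorem~\ref{thm:cremona}, even for $W=\PP^4$. In the
language of \cite{LS24}, the part of the motivic invariant of $f$ that is
supported on K3 surfaces is a sum of differences
$[S\times\PP^1]-[S'\times\PP^1]$ with $\Db(S)\simeq\Db(S')$.
\end{remark}

\begin{thebibliography}{BLMNPS21}

\bibitem[AKMW02]{AKMW02}
D.~Abramovich, K.~Karu, K.~Matsuki and J.~W\l odarczyk,
\emph{Torification and factorization of birational maps},
J. Amer. Math. Soc. \textbf{15} (2002), 531--572.

\bibitem[AT14]{AT14}
N.~Addington and R.~Thomas,
\emph{Hodge theory and derived categories of cubic fourfolds},
Duke Math. J. \textbf{163} (2014), 1885--1927.

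\bibitem[Bea86]{Bea86}
A.~Beauville,
\emph{Le groupe de monodromie des familles universelles d'hypersurfaces
et d'intersections compl\`etes},
Lecture Notes in Math. \textbf{1194}, Springer, 1986, 8--18.

\bibitem[BFGMP26]{BFGMP26}
V.~Benedetti, A.~Fay, J.~Gu\'er\'e, L.~Manivel and N.~Perrin,
\emph{An atomic criterion for irrationality without quantum computations},
arXiv:2607.26718.

\bibitem[BLMNPS21]{BLMNPS21}
A.~Bayer, M.~Lahoz, E.~Macr\`i, H.~Nuer, A.~Perry and P.~Stellari,
\emph{Stability conditions in families},
Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{133} (2021), 157--325.

\bibitem[BM01]{BM01}
T.~Bridgeland and A.~Maciocia,
\emph{Complex surfaces with equivalent derived categories},
Math. Z. \textbf{236} (2001), 677--697.

\bibitem[BMP26]{BMP26}
V.~Benedetti, L.~Manivel and N.~Perrin,
\emph{Quantum cohomology and irrationality of Gushel--Mukai fourfolds},
arXiv:2603.17487.

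\bibitem[CG72]{CG72}
C.~H. Clemens and P.~A. Griffiths,
\emph{The intermediate Jacobian of the cubic threefold},
Ann. of Math. (2) \textbf{95} (1972), 281--356.

\bibitem[Gu\'e26]{Gue26}
J.~Gu\'er\'e,
\emph{On the irrationality of cubic fourfolds},
arXiv:2603.04518.

\bibitem[GZ26]{GZ26}
H.~Guo and R.~Zhang,
\emph{Derived Torelli for Kuznetsov components of cubic fourfolds},
arXiv:2611.01716.

\bibitem[HL18]{HL18}
B.~Hassett and K.-W. Lai,
\emph{Cremona transformations and derived equivalences of K3 surfaces},
Compos. Math. \textbf{154} (2018), 1508--1533.

\bibitem[Huy17]{Huy17}
D.~Huybrechts,
\emph{The K3 category of a cubic fourfold},
Compos. Math. \textbf{153} (2017), 586--620.

\bibitem[Iri23]{Iri23}
H.~Iritani,
\emph{Quantum cohomology of blowups},
arXiv:2307.13555.

\bibitem[Iri26]{Iri26}
H.~Iritani,
\emph{Notes on the decomposition theorem for blowups},
preprint, 2026.

\bibitem[KKPY25]{KKPY25}
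L.~Katzarkov, M.~Kontsevich, T.~Pantev and T.~Y. Yu,
\emph{Birational invariants from Hodge structures and quantum
multiplication},
arXiv:2508.05105.

\bibitem[KS25]{KS25}
K.~Kemboi and E.~Segal,
\emph{The Fano of lines, the Kuznetsov component, and a flop},
preprint, 2025.

\bibitem[Kuz10]{Kuz10}
A.~Kuznetsov,
\emph{Derived categories of cubic fourfolds},
Progr. Math. \textbf{282}, Birkh\"auser, 2010, 219--243.

\bibitem[Kuz16]{Kuz16}
A.~Kuznetsov,
\emph{Derived categories view on rationality problems},
Lecture Notes in Math. \textbf{2172}, Springer, 2016, 67--104.

\bibitem[LS24]{LS24}
H.-Y. Lin and E.~Shinder,
\emph{Motivic invariants of birational maps},
Ann. of Math. (2) \textbf{199} (2024), 445--478.

\bibitem[MM09]{MM09}
R.~Miranda and D.~R. Morrison,
\emph{Embeddings of integral quadratic forms},
manuscript, 2009.

\bibitem[Nik80]{Nik80}
V.~V. Nikulin,
\emph{Integral symmetric bilinear forms and some of their applications},
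Math. USSR-Izv. \textbf{14} (1980), 103--167.

\bibitem[OAI26]{OAI26}
OpenAI,
\emph{Irrational cubic fourfolds with geometric K3 categories},
preprint, 2026, \url{https://github.com/openai/math}.

\bibitem[Orl97]{Orl97}
D.~Orlov,
\emph{Equivalences of derived categories and K3 surfaces},
J. Math. Sci. \textbf{84} (1997), 1361--1381.

\bibitem[Sin26]{Sin26}
S.~K. Singh,
\emph{Rationality of cubic fourfolds containing a plane},
arXiv:2611.39155.

\end{thebibliography}

\end{document}
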